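\documentclass{article}
\usepackage{amssymb, amsmath}

\newcommand \HH {{\cal H}}
\newcommand \la {\lambda}
\newcommand \Prob {\mathbb P}
\newcommand \Id {\mathrm{Id}}
\newcommand \Cov {\mathrm{Cov}}

\newtheorem {lemma} {Lemma}
\newtheorem {theorem} {Theorem}
\newtheorem {proposition} {Proposition}
\newtheorem {corollary} {Corollary}

\title{Brownian motion and translation flows of large genus.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction.}
\subsection{Limit distributions of translation flows.}

Let $g\geq 2$, let $\kappa=(\kappa_1,\dots,\kappa_\sigma)$ be a partition of $2g-2$, and let $\HH$ be a connected component of the stratum of abelian differentials of area $1$ with zeros of orders $\kappa_i$. Denote by $\Prob$ the Masur--Veech probability measure on $\HH$ and by ${\bf g}_t$ the Teichm\"uller flow. A surface $X\in\HH$ carries its vertical flow $h_t^+$ and its normalized area ${\mathfrak m}$.

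By the theorems of G.~Forni \cite{F} and of A.~Avila and M.~Viana \cite{AV}, the nonnegative exponents of the Kontsevich--Zorich cocycle satisfy $1=\theta_1>\theta_2>\dots>\theta_g>0$. Let $E_i\subset H^1(X,{\mathbb R})$ be the corresponding Oseledets lines. The following is due to A.I.~Bufetov \cite{B1,B2} and holds for almost every $X$.
\begin{enumerate}
\item To $v\in E_1\oplus\dots\oplus E_g$ there corresponds, linearly, a H\"older cocycle $\Phi_v^+(x,t)$ over $h_t^+$. If a horizontal segment closes the vertical arc $[x,h_t^+x]$ to a loop $\gamma$, then $\Phi^+_v(x,t)=v(\gamma)$.
\item For every Lipschitz function $f$ of zero average there is $v(f)\in E_2\oplus\dots\oplus E_g$ such that $\int_0^Tf\circ h_t^+(x)\,dt=\Phi^+_{v(f)}(x,T)+O(1+T^\epsilon)$ for every $\epsilon>0$, uniformly in $x$.
\end{enumerate}
Thus the limit distributions of ergodic integrals are the laws of the processes $\Phi_v^+(x,\tau)$, $0\le\tau\le1$, on the probability space $(X,{\mathfrak m})$. These laws are compactly supported and depend on the surface. The purpose of this paper is to identify them when the genus is large.

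\subsection{The limit of large genus.}

Fix $k\geq2$ and set $V_0=E_2\oplus\dots\oplus E_k$. A cocycle $\Phi_v^+$ with $v\neq0$ is unbounded, so $\Phi_v^+(\cdot,1)\neq0$. Choose a basis $v_2,\dots,v_k$ of $V_0$ for which the functions $\Phi^+_{v_i}(\cdot,1)$ are orthonormal in $L^2({\mathfrak m})$. Let $\eta_X$ be the law of
$$
\big(\Phi^+_{v_2}(x,\tau),\dots,\Phi^+_{v_k}(x,\tau)\big)_{0\le\tau\le1}
$$
in $C([0,1],{\mathbb R}^{k-1})$; here $X$ is fixed and only $x$ is random. Let ${\cal W}$ be the standard Wiener measure and $d$ the L\'evy--Prokhorov distance. The number $d(\eta_X,{\cal W})$ does not depend on the basis.

\begin{theorem}\label{main}
For every $k\geq2$ there are numbers $\epsilon_g$, tending to $0$ as $g\to\infty$, such that every non-hyperelliptic component $\HH$ of every stratum of genus $g\geq k$ satisfies
$$
\Prob\{X\in\HH:\ d(\eta_X,{\cal W})>\epsilon_g\}\le\epsilon_g .
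$$
\end{theorem}

For $k=2$ the measures $\eta_X$ are, up to normalization, those of Theorem 4 in \cite{B1}. We obtain a version of Donsker's theorem for these flows of zero entropy. Write ${\mathfrak S}_s[f,x](\tau)=\int_0^{\tau e^s}f\circ h_t^+(x)\,dt$.

\begin{theorem}\label{integrals}
For every $k\geq2$ there are numbers $\epsilon_g\to0$ such that the following holds for almost every $X$ in every non-hyperelliptic component of genus $g\geq k$. Let $f$ be a real Lipschitz function of zero average such that $v(f)$ has a nonzero component in one of $E_2,\dots,E_k$. Then the set of $s>0$ for which the law of
$$
{\mathfrak S}_s[f,x]\big/\|{\mathfrak S}_s[f,\cdot](1)\|_{2}
$$
is within $\epsilon_g$ of the Wiener measure on $C[0,1]$ has lower density at least $1-\epsilon_g$.
\end{theorem}

The first step of the proof, an estimate of second moments, also determines the scaling exponents.

\begin{corollary}\label{exponents}
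For every fixed $k\geq2$ we have $\theta_k\to1/2$ as $g\to\infty$, uniformly over non-hyperelliptic components.
\end{corollary}

{\bf Remark.} Hyperelliptic components must be excluded. For $v\in E_2$ the ratio $\|\Phi_v^+(\cdot,1)\|_2/\|\Phi^+_v(\cdot,\frac12)\|_2$ is at most $2$, and its logarithm has mean $\theta_2\log2$. By Fatou's lemma, the conclusion of Theorem \ref{main} therefore forces $\limsup\theta_2\le1/2$. On hyperelliptic components $\theta_2\to1$, by the work of F.~Yu and of A.~Eskin, M.~Kontsevich, M.~M\"oller and A.~Zorich \cite{EKMZ}.

\subsection{Earlier work and the scheme of the proof.}

The value $1/2$ for the limit of $\theta_2$ was conjectured by M.~Kontsevich and A.~Zorich \cite{KZ}. H.~Rajabzadeh and P.~Safaee \cite{RS} obtained the upper bound $1/2$ along a special family of invariant loci. The exponents give the size of ergodic integrals \cite{Z,F} but say nothing on their law. Gaussian laws have been found in the different regime of eigenvalues of modulus one; see E.~Paquette and Y.~Son \cite{PS}. The local geometry of surfaces of large genus is studied in \cite{MRR,BRV}.

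In Section 2 we show that an event which is likely for a uniform permutation, decorated with independent uniform variables, is likely for the Masur--Veech measure. The change of variables, and the use of time reversal and of flows of finite energy, are adapted from C.~Sabot's work on Dirichlet environments \cite{S1,S2}. The role of short cycles is that of the conditioning method of R.~Robinson and N.~Wormald \cite{RW}, with A.~Aggarwal's volume asymptotics \cite{A} in place of a second moment. The relation between volumes and pairs of long cycles goes back to \cite{DGZZ}.

The space $V=E_1\oplus\dots\oplus E_k$ depends only on the horizontal foliation. In Section 3 we keep this foliation fixed and vary the widths of the zippered rectangles. The two sides of a horizontal interval then slide against each other, and this decorrelates the vertical flow. In Section 4 we deduce that the variance grows linearly. In Section 5 we bound fourth moments and identify the limit.

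\section{Random zippered rectangles.}
\subsection{Definitions and notation.}

Fix $k$ and a sequence of strata with $g\to\infty$, and set $n=2g+\sigma$. Constants $c,C$ do not depend on the stratum. The letter $\Lambda$ stands for a deterministic quantity $n^{o(1)}$ which may increase from line to line. ``W.h.p.'' means with probability tending to $1$.

Label the zeros and use Lebesgue measure in period coordinates. By \cite{A},
$$
2(n-1)\,\mathrm{vol}\{\mathrm{area}\le1\}=(4+o(1))\prod(\kappa_i+1)^{-1}.
$$
The ratio of the volumes of the odd and even spin components tends to $1$ \cite{CMSZ}, and the volumes of hyperelliptic components are superexponentially small \cite{AEZ}. By the classification \cite{KZ2}, each non-hyperelliptic component has at least a third of the volume of its stratum when $g$ is large. So we may work with the whole stratum.

We mark a point $x_0\in X$, allow all areas, and give the pairs $(X,x_0)$ the weight $e^{-\mathrm{area}}$. The total mass is
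\begin{equation}\label{mass}
(2+o(1))\,(n-1)!\prod(\kappa_i+1)^{-1}.
\end{equation}
From now on $\Prob$ is this measure, normalized. The area is independent of the shape of $X$, and ${\bf g}_t$ preserves $\Prob$. It therefore suffices to prove Theorem \ref{main} for the processes $\Phi_v^+(x,\tau s)$ with one deterministic $s$ of our choice. All $L^p$ norms on $X$ refer to normalized area.

We use Veech's zippered rectangles \cite{V} over horizontal intervals $I$ with left end $x_0$. The data are two orderings $\pi_t,\pi_b$ of $n$ letters (the top and bottom {\it rows}), widths $\la_\alpha>0$, and a vector $\tau$ such that
$$
a_i=\sum_{\pi_t\alpha\le i}\tau_\alpha>0,\qquad b_i=-\sum_{\pi_b\alpha\le i}\tau_\alpha>0\qquad(0<i<n).
$$
The rectangle $\alpha$ has height $h_\alpha=a_{\pi_t\alpha}+b_{\pi_b\alpha}$. An orbit enters it through the top interval of $\alpha$ and leaves it through the bottom interval; $T$ is the resulting interval exchange. The measure is $e^{-\sum\la_\alpha h_\alpha}d\la\,d\tau$. For $v\in H^1(X,{\mathbb R})$, let $v_\alpha$ be its value on the loop which crosses the rectangle $\alpha$ and returns along $I$.

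The sum $H=\sum h_\alpha=\sum_{i<n}(a_i+b_i)$ is the total length of the vertical separatrices up to the interior of $I$. It increases under Rauzy--Veech induction. The zippered rectangle of {\it level} $s$ is the first one with $H\geq ns$. The flow ${\bf g}_{\log s}$ takes level $s$ to level $1$. Backward induction depends only on $(\pi,\tau)$. This has two consequences.
\begin{enumerate}
\item Given $(\pi,\tau)$ at some level, the $\la_\alpha$ are independent exponential variables with means $w_\alpha=1/h_\alpha$.
\item In the coordinates $v_\alpha$, the space $V=E_1\oplus\dots\oplus E_k$ is a function of $(\pi,\tau)$.
\end{enumerate}

\subsection{Heights as a circulation.}

Close both rows into cycles $C_t,C_b$ with an extra letter $*$. An {\it arc} is a set of consecutive letters of one of these cycles. Let $\alpha_t,\alpha_b$ be the last letters of the rows and $\beta_t,\beta_b$ the first ones. Let $G$ be the oriented graph with edges $x\to C_tx$ and $x\to C_bx$. Let $\Gamma$ be obtained from $G$ by deleting $*$ and adding an edge from $\alpha_t$ to $\alpha_+=C_t\alpha_b$.

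Complex conjugation exchanges the rows and the sign of $a_n$. So we only consider the case $a_n>0$, which carries half of the mass. Level $1$ is then the domain $H-h_{\alpha_b}<n\le H$.

Put the numbers $a_i$, $b_i$ on the corresponding edges of $\Gamma$, except that $\alpha_b\to\alpha_+$ carries $h_{\alpha_b}$ and the added edge carries $a_n$. This is a unimodular identification of the vectors $\tau$ with the positive circulations $z$ on $\Gamma$, and $h_\alpha$ is the flux through $\alpha$. For an edge $e$ from $\beta$ to $\alpha$ set
$$
U_e=z_e/h_\beta,\qquad U'_e=z_e/h_\alpha .
$$
The $U_e$ form a stochastic matrix $P$ with $hP=h$. Write $\det'(\Id-P)$ for the product of the eigenvalues other than the trivial zero. If $\Gamma$ is strongly connected, then
\begin{equation}\label{jac}
dz=\frac{H}{\det'(\Id-P)}\prod_\alpha h_\alpha^{\mathrm{out}(\alpha)-1}\,dU\,\frac{dH}{H},
\end{equation}
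where $\mathrm{out}(\alpha)$ is the out-degree. Indeed, $\prod dz_e=\prod h_\alpha^{\mathrm{out}(\alpha)-1}dh\,dU$. The conservation laws at the vertices $\alpha\neq\beta$ contribute the inverse of the principal minor of $\Id-P$ at $\beta$, and this minor equals $(h_\beta/H)\det'(\Id-P)$.

All out-degrees equal $2$, except that of $\alpha_b$, which is $1$. Integration over $\la$ gives $\prod h_\alpha^{-1}$. Integration of $dH/H$ over level $1$ gives $-\log(1-h_{\alpha_b}/H)\geq h_{\alpha_b}/H$. Hence, for each $\pi$ with $\Gamma$ strongly connected,
\begin{equation}\label{lower}
\text{the mass in the variables $U$ is at least }\ dU/{\det}'(\Id-P).
\end{equation}

\subsection{The random permutation.}

The cycles of $\rho=C_b^{-1}C_t$ correspond to the zeros and to $x_0$. Let ${\mathfrak P}$ be the set of pairs of rows, up to renaming of letters, with the cycles of $\rho$ labelled as follows. One cycle is $(*\ \alpha_0)$. For some $j$, the $j$-th cycle contains $\alpha_t$ and has length $\kappa_j+2$. For $i\neq j$, the $i$-th cycle has length $\kappa_i+1$. When $\Gamma$ is strongly connected, such rows define surfaces of our stratum.

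Let ${\bf P}$ be the law under which $\pi$ is uniform in ${\mathfrak P}$ and the transition probabilities $U$ are uniform and independent at different vertices. Given $j$, we may fix $\rho$, $*$ and $\alpha_t$. Then $C_t$ is a uniform long cycle, conditioned on $C_t\alpha_t=*$ and on $C_b=C_t\rho^{-1}$ being a long cycle. Note that $\rho$ has no fixed points.

\begin{lemma}\label{pattern}
The conditioning event has probability $(2+o(1))n^{-2}$, and $|{\mathfrak P}|$ is asymptotic to (\ref{mass}). If $q\le n^{1/3}$ further values of $C_t$ are prescribed consistently, without closing a cycle of $C_t$ or $C_b$, then they occur with ${\bf P}$-probability $n^{-q}(1+O(q^2/n))$.
\end{lemma}

Proof. By a formula of G.~Boccara \cite{Bo}, an even permutation of $m$ letters with cycle lengths $\mu_i$ is a product of two $m$-cycles in
$$
(m-1)!\int_0^1\prod_i\big(x^{\mu_i}-(x-1)^{\mu_i}\big)\,dx
$$
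ways. Let $m'$ be the number of non-fixed points. The integrand is symmetric about $1/2$, and on $[1/2,1]$ it differs from $x^{m'}$ by at most $(x^2+(1-x)^2)^{m'/2}-x^{m'}$. So the integral is $2/m'+O(m'^{-2})$.

Prescribing $C_tx=y$ means prescribing $C_b\rho x=y$. Deleting $y$ from both cycles gives the same counting problem with one letter less, for the permutation $(\rho x\ y)\rho(x\ y)$, which has at most four new fixed points. So the number of pairs of long cycles with $q+1$ prescribed values is $(n-q-1)!\,(2/n)(1+O((q+1)/n))$. To count ${\mathfrak P}$, take $q=0$, divide by the number $\prod_{i\ne j}(\kappa_i+1)$ of symmetries of $\rho$, and sum over $j$, using $\sum(\kappa_j+1)=n-2$. The Lemma is proved.

\begin{lemma}\label{expand}
Under ${\bf P}$ the following holds w.h.p.

(a) Every set $A$ containing at most half of the vertices of $G$ has at least $c|A|$ outgoing edges, and $\Gamma$ is strongly connected.

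(b) If $A$ is a union of at most $a$ top arcs and $B$ of at most $a$ bottom arcs, then
\begin{equation}\label{mix}
c|A||B|/n-Ca\log n\le|A\cap B|\le C|A||B|/n+Ca\log n .
\end{equation}
\end{lemma}

Proof. (a) Suppose that $|A|=a$ and that $A$ consists of at most $\epsilon a$ arcs in each row. Then $|\rho A\setminus A|\le2\epsilon a$, so $A$ is made of at most $a/2$ full cycles of $\rho$ and $2\epsilon a$ pieces of cycles. There are at most $\binom{(n+1)/2}{\le a/2}\binom{n+1}{\le2\epsilon a}^2$ such sets. A given set consists of at most $\epsilon a$ arcs of a uniform long cycle with probability at most $2\binom{n+1}{\le2\epsilon a}/\binom{n+1}{a}$. For small $\epsilon$ the product is at most $n\binom{n+1}a^{-1/4}$. Its sum over $a\geq a_0$ is $O(n^{-3})$ for a large constant $a_0$, which absorbs the conditioning. Smaller sets have an outgoing edge.

A proper subset closed under the edges of $\Gamma$ is a final segment of both rows, containing $\alpha_b$ but not $\alpha_0$. By expansion, it or its complement is bounded. Then $\alpha_b$ or $\alpha_0$ is at bounded distance from $*$ along $C_t$, which has probability $O(1/n)$ by Lemma \ref{pattern}.

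(b) By the symmetry of the rows, and after splitting $B$ into boundedly many parts, we may assume $m=|B|\le\epsilon|A|$. Rename the letters so that $C_tx=x+1$, and drop the conditioning. Then $\rho$ is uniform in its conjugacy class. Fix $A$, and the initial letters and lengths of the arcs of $B$. It suffices to show that (\ref{mix}) fails with probability at most $n^{-10a}$.

Reveal these arcs step by step: an input $x$ gives the output $y=\rho^{-1}x$ and the next input $y+1$. Stop if an input repeats. Call an input or output {\it old} if the letter has already occurred, and {\it new} otherwise. The conditional law is invariant under permutations of the letters which have not occurred. Hence a new output is uniform among these letters, and a new input gives an old output with probability $O(m/n)$. Let $\nu$ count the latter events.

Call new outputs and initial letters {\it seeds}, and let $\nu'$ count the new outputs within distance $2$ of an earlier seed. By Chernoff's bound, $\nu+\nu'\le C(m^2/n+a\log n)$ with the required probability.

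Let $\mu$ be the number of old non-initial inputs. There are at most $\mu+\nu+a$ old outputs, and each is an earlier input. So the outputs and initial letters split into runs of consecutive letters, each run being a seed followed by old outputs. An old non-initial input $y+1$ was an output before $y$, so it is a seed and the run of $y$ ends next to it. Among these $\mu$ runs, at most $(\mu+\nu+a)/2$ have length at least $3$. Each of the others gives two seeds within distance $2$. Thus $\mu\le C(\nu+\nu'+a)$.

All but $C(m^2/n+a\log n)$ outputs are therefore new, and a new output lies in $A-1$ with conditional probability between $|A|/3n$ and $2|A|/n$. Chernoff's bound gives (\ref{mix}) if $\epsilon$ is small. The Lemma is proved.

\medskip

We also need three local facts, which follow from Lemma \ref{pattern}. Both edges entering a vertex $y$ are determined by $C_t^{-1}y$, so a cycle of length $l$ in $G$ prescribes $l$ values of $C_t$. It must use both rows.

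(L1) For fixed $l_0$, the numbers of oriented cycles of lengths $l\le l_0$ converge to independent Poisson variables with means $(2^l-2)/l$. This is the method of factorial moments.

(L2) For fixed $l_0,m$, w.h.p. these cycles are disjoint and avoid $\alpha_t,\alpha_b$. Moreover, if ${\cal S}$ is their union with $\{\alpha_t,\alpha_b\}$, every oriented path of length at most $m$ with both ends in ${\cal S}$ runs along a cycle. Indeed, each excluded configuration prescribes more values than it has free vertices.

(L3) Let $X_l$ count the cycles of length $l\le\log^3n$ in which no vertex is $\rho$-adjacent to another, or equal or $\rho$-adjacent to $*$ or $\alpha_t$. Then
$$
{\bf E}X_l=\frac{2^l-2}l\big(1+O(l^2/n)\big),\qquad \mathrm{Var}\,X_l\le{\bf E}X_l+O(4^ll^4/n).
$$
For the variance, fix one cycle. If a second one meets it and has $i\geq1$ runs of new vertices, then the last vertex of each run is determined, which costs a factor $n^{-i}$. There are at most $2^ll^{4i}$ shapes.

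\subsection{Comparison with the Masur--Veech measure.}

\begin{proposition}\label{contig}
An event in the variables $(\pi,U)$ which holds w.h.p. under ${\bf P}$ holds w.h.p. under $\Prob$, conditioned on $a_n>0$.
\end{proposition}

Proof. Let ${\cal E}$ be the event, intersected with that of Lemma \ref{expand}. By (\ref{mass}), (\ref{lower}) and Lemma \ref{pattern}, it suffices to prove
\begin{equation}\label{half}
\liminf{\bf E}\big[1_{\cal E}/{\det}'(\Id-P)\big]\geq1/2,
\end{equation}
since ${\cal E}$ then carries almost all the available mass.

Let $P_0$ be the simple random walk on $G$ and $\Pi$ the projection on constants. By Cheeger's inequality, $\mathrm{Re}\langle(\Id-P_0)F,F\rangle\geq c\|F\|^2$ for $F\perp1$. Apply the identity $-\log(1-\mu)=\int_0^\infty e^{-t}(e^{t\mu}-1)\,dt/t$ to the nontrivial eigenvalues, and cut the integral at $\log^2n$. This gives
$$
-\log{\det}'(\Id-P_0)=\sum_{l\le\log^3n}\frac{q_l}l(\mathrm{tr}\,P_0^l-1)+o(1),\qquad q_l=\int_0^{\log^2n}\frac{e^{-t}t^{l-1}}{(l-1)!}\,dt .
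$$
To bound this from below, keep the powers of the cycles ${\mathfrak c}$ of length at most $l_0$, and the cycles counted by $X_l$ for $l>l_0$. By (L3), the sum $\sum_{l>l_0}q_l(2^{-l}X_l-1/l)$ has $L^2$ norm $O(2^{-l_0/2})+o(1)$. Up to an error of this size, the lower bound is
$$
-\sum_{\mathfrak c}\log(1-2^{-|{\mathfrak c}|})-\sum_{l\le l_0}1/l .
$$

Extend $P$ to $*$ as a transient state. Then $\det'(\Id-P)=\det(\Id-P+\Pi)$ is affine in each row. Condition on $\pi$ and on the rows of $P$ at the vertices of the short cycles. The conditional mean is $\det'(\Id-P_1)$, where $P_1$ differs from $P_0$ only in the rows of ${\cal S}$.

The series $(\Id-P_0+\Pi)^{-1}=\frac12\sum_i((\Id+P_0-\Pi)/2)^i$ converges geometrically. By (L2), its restriction to ${\cal S}$ tends to $(\Id-P_0|_{\cal S})^{-1}$, and its entries from the outside successors of ${\cal S}$ to ${\cal S}$ tend to zero. The formula for the determinant of a finite rank perturbation gives
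$$
\frac{\det'(\Id-P_1)}{\det'(\Id-P_0)}=\prod_{\mathfrak c}\frac{1-p_{\mathfrak c}}{1-2^{-|{\mathfrak c}|}}+o(1),\qquad p_{\mathfrak c}=\prod_{e\in{\mathfrak c}}U_e .
$$
So, up to a factor tending to $1$ in probability as $n\to\infty$ and then $l_0\to\infty$,
$$
1/{\det}'(\Id-P_1)\geq Z_{l_0}:=\exp\Big(-\sum_{l\le l_0}1/l\Big)\prod_{\mathfrak c}(1-p_{\mathfrak c})^{-1}.
$$
For a cycle of length $l\geq2$ we have ${\bf E}(1-p_{\mathfrak c})^{-1}=\sum_{j\geq1}j^{-l}$ and ${\bf E}(1-p_{\mathfrak c})^{-3/2}=1+\frac322^{-l}+O(3^{-l})$. In the Poisson limit (L1), the variables $Z_{l_0}$ are thus bounded in $L^{3/2}$, and their means tend to
$$
\exp\Big(-\sum_{l\geq1}\frac{2^{1-l}}l+\sum_{j\geq3}\sum_{l\geq1}\frac{2^l-2}{l\,j^l}\Big)=\frac14\prod_{j\geq3}\frac{(j-1)^2}{j(j-2)}=\frac12 .
$$
Finally, by the Cauchy--Schwarz inequality, the conditional mean of $1_{\cal E}/\det'(\Id-P)$ is at least the squared conditional probability of ${\cal E}$ divided by $\det'(\Id-P_1)$. This proves (\ref{half}) and the Proposition.

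\subsection{Estimates for the heights.}

Call a letter {\it wide} if $w_\alpha>n^{0.49}$.

\begin{proposition}\label{good}
At any given level in $[1,2]$, w.h.p. (\ref{mix}) holds together with the following properties.

(G1) All $h_\alpha\le\Lambda$, all $w_\alpha\le\Lambda\sqrt n$, and all $z_e\geq n^{-2}$.

(G2) If $B$ is the intersection of a top arc and a bottom arc, and $y\geq1$, then $\#\{\alpha\in B:w_\alpha>y\}\le\Lambda(1+|B|/y^2)$.

(G3) Any two wide letters are at least $n^{0.7}$ places apart in each row.
\end{proposition}

A level with these properties, and with $\pi\in{\mathfrak P}$, is called {\it good}. Other levels are called good if they are so after rescaling.

Proof. By Proposition \ref{contig} we may work under ${\bf P}$. It suffices to obtain the bounds with $n^{C\epsilon}$ in place of $\Lambda$, for each small $\epsilon$. Fix $\pi$ as in Lemma \ref{expand}. Let ${\bf P}'$ be the law under which the reversed probabilities $U'$ are uniform and independent at different vertices. Formula (\ref{jac}) and its analogue for the reversed graph give
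\begin{equation}\label{reverse}
d{\bf P}=\frac{h_{\alpha_+}h_{\alpha_b}}{2h_{\beta_t}h_{\beta_b}}\,d{\bf P}'.
\end{equation}

For a function $\varphi$ on the edges, set $Z(\varphi)=\sum\varphi_e(1+\log U_e)$, and define $Z'(\varphi)$ likewise from $U'$. The terms are independent at different vertices, and centred with boundedly many exceptions. Hence ${\bf E}e^{Z(\varphi)}$ and ${\bf E}'e^{Z'(\varphi)}$ are bounded whenever $\varphi\geq-0.9$ and $\|\varphi\|_2$ is bounded.

Let $\bar h$ be the geometric mean of the heights. If inflow minus outflow of $\varphi$ equals $\delta_\alpha-1/n$, then
\begin{equation}\label{flow}
\log(h_\alpha/\bar h)=Z(\varphi)-Z'(\varphi).
\end{equation}

Take a large $m$. Call $\alpha$ {\it tame} if its incoming and its outgoing neighbourhoods of depth $2m$ in $\Gamma$ are full binary trees avoiding the vertices at which $\Gamma$ differs from $G$. Put $2^{-i}$ on the incoming edges of depth $i\le m$, or $-2^{-i}$ on the outgoing ones. The remaining divergence has norm at most $2^{-m/2}$. By expansion, it is removed by a correction of $\ell^2$ norm at most $\epsilon$. We obtain $\varphi_\alpha^+\geq-\epsilon$ and $\varphi^-_\alpha\le\epsilon$, of bounded norm, satisfying (\ref{flow}).

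By Lemma \ref{pattern} the expected number of non-tame vertices is bounded. So w.h.p. there are at most $\log\log n$ of them, and each is joined in both directions to tame vertices by oriented paths of at most that length. Along an edge from $\beta$ to $\alpha$ we have $h_\alpha\geq U_eh_\beta$. Thus, w.h.p., the height of a non-tame vertex is bounded above and below, up to a factor $\Lambda$, by heights of tame vertices chosen from $\pi$.

In particular, on an event of ${\bf P}$-probability $1-o(1)$, the density in (\ref{reverse}) is at most $\Lambda e^{-Z'(\varphi)}$ with $\varphi\le4\epsilon$ of bounded norm. By the Cauchy--Schwarz inequality, events of ${\bf P}'$-probability $O(1/n)$ are negligible for ${\bf P}$. The exponential moments now show that w.h.p., for all $\alpha$ for which the corresponding tree of depth $m$ is full,
\begin{equation}\label{local}
n^{-C\epsilon}\,\Xi_\alpha^{-1}\le h_\alpha/\bar h\le n^{C\epsilon}\prod_{\text{outgoing tree}}U_e^{-1},\qquad \Xi_\alpha=\prod_{\text{incoming tree}}U_e^{-2^{-\mathrm{depth}(e)}} .
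\end{equation}

W.h.p., the sum of $-\log U_e$ over the outgoing tree of depth $2m$ is at most $3\log n$ for every tame $\alpha$. Follow $m$ edges with $U_e\geq1/2$ from $\alpha$. One of the $m$ side edges, together with the tree of depth $m$ issuing from its end $\beta$, contributes at most $(3/m)\log n$ to this sum. Applying (\ref{local}) to $\beta$ gives $h_\alpha\le n^{C\epsilon}\bar h$. Since $n\le H\le4n$, we get $n^{-C\epsilon}\le\bar h\le4$ and the upper bound for all heights. We also get $w_\alpha\le n^{C\epsilon}\Xi_\alpha$, with $\Xi_\alpha=1$ for non-tame vertices.

Each $\Xi_\alpha$ has bounded moments of every order less than $2$, and shares variables with boundedly many others. Split the letters into boundedly many independent classes and apply Chernoff's bound to the $O(n^4)$ sets $B$ and to dyadic $y$. This gives (G2). The union bound gives $w_\alpha\le n^{1/2+C\epsilon}$ and $U_e\geq n^{-1.1}$, whence (G1).

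Two wide letters have $\Xi_\alpha\Xi_\beta>n^{0.96}$. For the $O(n^{1.7})$ independent pairs close in a row, use the moment of order $1.9$. In a dependent pair each $U_e^{-1}$ has exponent at most $3/4$, so the moment of order $1.3$ is bounded, and there are $O(n)$ such pairs. This gives (G3), and the Proposition is proved.

\section{Decay of correlations.}
\subsection{Sliding.}

In Sections 3.1--3.3 we fix good data $(\pi,\tau)$ at a level in $[1,2]$, and probabilities refer to $\la$. If $B$ is contained in an arc of $l$ letters and $y\geq1$, then (G1) and (G2) give
\begin{equation}\label{sumw}
\sum_Bw_\alpha\le|B|y+\Lambda\big(l/y+\max_Bw_\alpha\big),\qquad\sum_\alpha w_\alpha^2\le\Lambda n,\qquad n/4\le\sum_\alpha w_\alpha\le\Lambda n .
\end{equation}
The {\it mean} intervals of a letter are those obtained for $\la=w$. Set
$$
M=n^{0.001},\qquad r=(n/M^5)^{1/2}.
$$
A {\it district} is an interval $J=[in/M,(i+1)n/M]\subset[0,\sum w_\alpha]$. Its {\it margins} are the two end pieces of length $n/M^2$, and the rest is its {\it core}.

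Choose a set $C_J$ of $\lceil r^2\rceil$ {\it control letters} with $w_\alpha\le\Lambda$, whose mean top intervals lie in the middle third of the left margin and whose mean bottom intervals lie in the middle third of the right margin. By (\ref{sumw}), (\ref{mix}) and (G2), there are at least $n/(\Lambda M^4)$ candidates. The variable
$$
\delta_J=\sum_{C_J}(\la_\alpha-w_\alpha)
$$
has a log-concave density, bounded by $\Lambda/r$. The {\it reference configuration} is obtained by replacing the widths of all control letters by their means. We divide it into {\it cells} of length $r$.

Outside an event of probability $O(n^{-10})$, which we disregard, the following hold.
\begin{enumerate}
\item All $\la_\alpha\le w_\alpha\log^2n$, and the area is $n+O(n^{0.6})$.
\item All intervals are within $\Lambda\sqrt n$ of their mean positions.
\item All $|\delta_J|\le r^*$, for a fixed $r^*\le\Lambda r$.
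\item In an arc of $l\geq n^{0.4}$ letters, at most $3\epsilon l$ have $\la_\alpha<\epsilon w_\alpha$, for any $\epsilon\geq n^{-0.1}$.
\end{enumerate}
In particular, an interval of length $l\geq n^{0.4}$ meets at most $\Lambda l$ letters of each row.

We reveal first the widths of all non-control letters. We reveal the widths in $C_J$ when the orbit first crosses $J$, and then call $J$ {\it used}. The passage through $J$ does not depend on the other control letters, because each of them has both its intervals on the same side of the crossing point.

A letter is {\it regular} if it is not wide and its mean bottom interval lies in the core of an unused district $J$, at distance more than $n^{0.6}$ from the mean top intervals of all wide letters. If the orbit leaves a regular rectangle at reference coordinate $\zeta$, then it enters the next one at reference coordinate $\zeta-\delta_J$, where $\delta_J$ is independent of everything revealed.

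\begin{lemma}\label{step}
Suppose that the orbit leaves a regular rectangle at $\zeta$.

(a) Let $B$ be a set of non-wide letters, known at this moment, and let $\epsilon\geq1/M$. If each cell within $r^*$ of $\zeta$ meets at most $\epsilon^2r$ top intervals from $B$, then the next letter is in $B$ with probability at most $\Lambda\epsilon$.

(b) If at most $q$ districts are used after this crossing, then the next letter is irregular with probability at most $\Lambda\sqrt{q/M}$.
\end{lemma}

Proof. By (\ref{sumw}) with $y=1/\epsilon$, the letters of $B$ occupy length at most $\Lambda\epsilon r$ in each of these cells. This gives (a). In (b), the next letter cannot be wide. The other irregular letters lie in at most $n^{0.03}$ bottom arcs, with at most $\Lambda qn/M$ letters in all. By (\ref{mix}), at most $\Lambda qr/M$ of them meet a given cell, and (a) applies.

\subsection{Visits to small sets.}

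The following estimate holds for each initial rectangle separately. It is needed because a cocycle might a priori be concentrated on very few rectangles.

\begin{lemma}\label{small}
Let $Y,K$ be fixed positive powers of $n$ with $Y^{100}\le K\le M^{1/10}$. Let $A$ be a set of at most $n/K$ letters, depending only on $(\pi,\tau)$. Start from a given relative position in a rectangle whose mean bottom interval lies in a core. With probability at least $1-K^{-1/6}$, none of the next $Y$ rectangles both belongs to $A$ and is entered later than time $\Lambda$. The same holds for the backward flow, with the rows exchanged.
\end{lemma}

Proof. Let $\beta_0$ be the initial letter. For $i<Y$, let $\beta_{i+1}$ be the wide letter whose mean top interval is within $n^{0.6}$ of the mean bottom interval of $\beta_i$, as long as there is one. It is unique by (G3). Declare used all districts meeting the mean bottom intervals of the $\beta_i$. The orbit follows $\beta_0,\dots,\beta_i$ for some $i$, which takes time at most $\Lambda$, and then enters a non-wide rectangle. We show that this one is likely to be regular.

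Fix $i$, and let $J$ be the district of the first crossing. Condition on all widths except those of the letters of $C_J$ whose mean intervals are farther than $n^{0.7}$ from the mean bottom intervals of $\beta_0,\dots,\beta_i$. At least half of $C_J$ remains free. The position of the exit from $\beta_i$, relative to the nearby top intervals, is an affine function of the free widths. The coefficient of a free letter is minus the number of crossings lying between its top and bottom intervals, so it lies in $[-Y-1,-1]$. Thus the position has density at most $\Lambda/r$ and range at most $\Lambda Yr$. As in Lemma \ref{step}, and summing over $i$, the first non-wide letter is irregular with probability at most $\Lambda Y^{5/2}M^{-1/2}$. By Lemma \ref{step}(b), the same bound covers all subsequent letters.

Set $\epsilon=K^{-1/5}$, and let $A_0$ consist of the non-wide letters of $A$. In the reference configuration, let ${\cal U}_i$ be the set of cells meeting more than $\epsilon^2r$ top intervals from $A_i$. Let $A_{i+1}$ consist of the non-wide letters whose bottom interval is within $r^*$ of a cell of ${\cal U}_i$. Then $r|{\cal U}_0|\le2n/(K\epsilon^2)$, and (\ref{mix}) gives
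$$
\epsilon^2r|{\cal U}_{i+1}|\le\Lambda r^2|{\cal U}_i||{\cal U}_{i+1}|/n+\Lambda\big(|{\cal U}_i|+|{\cal U}_{i+1}|\big).
$$
Since $K\epsilon^4$ is a positive power of $n$, induction yields $|{\cal U}_{i+1}|\le n^{-0.4}|{\cal U}_i|$. So ${\cal U}_2$ and $A_3$ are empty.

By Lemma \ref{step}(a), a regular letter outside $A_{i+1}$ is followed by a letter of $A_i$ with probability at most $\Lambda\epsilon$. Hence, with probability at least $1-\Lambda Y\epsilon$, the orbit stays outside $A_0\cup A_1\cup A_2$ from the third step after the first regular letter. The Lemma is proved.

\subsection{Bounded functionals.}

Let $L_1<L\le n^{10^{-6}}$ be fixed positive powers of $n$. A {\it test function} is a smooth $\psi$ supported in $[L_1,L]$ with $|\psi^{(m)}|\le C_mL_1^{-m}$ for all $m\geq0$. A {\it functional of length} $y$ is a function of the initial height and of the sequence of rectangles met in time $[0,y]$, given by a rule which depends only on $(\pi,\tau)$. Covariances are taken on $(X,{\mathfrak m})$.

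\begin{lemma}\label{bounded}
If $u_1,u_2$ are functionals of length $y\le L$, bounded by $1$, then
$$
{\mathbb E}\,\Big|\int\psi(t)\,\Cov(u_1,u_2\circ h^+_{y+t})\,dt\Big|^2\le M^{-1/10}.
$$
\end{lemma}

Proof. Divide the top row into blocks of about $R=n^{0.495}$ letters. Merge all blocks within $n^{0.55}$ places of a wide letter into one set. This gives a partition of $I$ into {\it atoms}. By (\ref{sumw}), the length of an atom is at most $\Lambda$ times its number of letters. Define the {\it noisy flow}: it moves vertically, and on reaching $I$ it jumps to a uniform point of the same atom. It is a Markov process preserving ${\mathfrak m}$.

The expectation in the Lemma is that of a quantity bounded by $CL^2$, depending on the initial heights and the itineraries of four orbits of duration $3L$ with independent uniform starting points. We claim that the joint law of these data changes by at most $M^{-1/9}$ in total variation when the flow is replaced by the noisy one.

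Up to an error $\Lambda/M$, the starting points are independent of the control widths. Up to an error $\Lambda LM^{-1/4}$, there are at most $M^{1/4}$ crossings. Run the orbits one after another. By Lemma \ref{step}(b), all letters are regular, up to an error $\Lambda M^{-1/8}$. At a regular step, the noise averages the density of $\zeta-\delta_J$ over intervals of length at most $\Lambda R$, fixed in the reference configuration. This density is unimodal and bounded by $\Lambda/r$, so it changes by at most $\Lambda R/r=\Lambda M^{-5/2}$ in $L^1$. Summing over the steps proves the claim.

It remains to treat the noisy flow for fixed $\la$. Let ${\cal U}$ be a union of atoms of length at most $|I|/2$, made of $a$ blocks. Since $\sum\la_\alpha^2\le\Lambda n$, the Cauchy--Schwarz inequality shows that at least $n/\Lambda$ letters have their bottom interval outside ${\cal U}$. They form at most $a+1$ arcs. By (\ref{mix}), at least $aR/\Lambda$ of them have their top interval in ${\cal U}$. By property 4 above, their total width is at least $aR/\Lambda\geq|{\cal U}|/\Lambda$.

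Thus the chain on atoms has Cheeger constant at least $1/\Lambda$. If ${\cal P}$ is the transition operator on $I$, then $\|(\Id-{\cal P})^{-1}\|\le\Lambda$ on functions of zero mean in $L^2(I)$.

Let ${\cal L}$ be the generator of the noisy flow, and let $\varphi\in L^2(X)$ have zero mean. Solve $({\cal P}-\Id)F_0=\int_0^h\varphi$ on $I$, and extend $F_0$ to the rectangles by integrating $\varphi$ upwards. Since $h\le\Lambda$, this gives ${\cal L}F=\varphi$ with $\|F\|_2\le\Lambda\|\varphi\|_2$. By the Markov property the covariance has the form $\langle\varphi_1,e^{t{\cal L}}\varphi_2\rangle$, with bounded $\varphi_i$ of zero mean. Write $\varphi_2={\cal L}^mF$ and integrate by parts $m$ times. The integral against $\psi$ is at most $C_mL(\Lambda/L_1)^m$, which is less than $1/n$ for a large fixed $m$. The Lemma is proved.

\subsection{Moments.}

Consider bounded functions $f_v$ on $X$, linear in $v\in V$ and independent of $x_0$. Call the family {\it adapted} if, at every good level in $[1,2]$, the restriction of $f_v$ to the rectangle $\alpha$ is a function of the height, determined by $(\pi,\tau)$ and the coordinates of $v$, with vertical integral $v_\alpha$. Set
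$$
\Phi_v(x,y)=\int_0^yf_v\circ h_t^+(x)\,dt,\qquad D_p(v)=\sup_{0\le y\le1}\|\Phi_v(\cdot,y)\|_p .
$$
Let $\chi$ be supported in $[0,y]$, $y\le L$, with $|\chi|,|\chi'|\le C$, and let $u_v=\int\chi(t)f_v\circ h_t^+\,dt$.

\begin{proposition}\label{decor}
Let $L$ be a sufficiently small fixed power of $n$, let $f_v$ be adapted, and let $a,b$ be positive integers with $p=a+b\le4$. Then w.h.p., for all $v\in V$,
$$
\Big|\int\psi(t)\,\Cov(u_v^a,u_v^b\circ h^+_{y+t})\,dt\Big|\le L^{-3}D_p(v)^p .
$$
This holds simultaneously for any $O(\log n)$ given triples $(y,\chi,\psi)$.
\end{proposition}

Proof. The conclusion concerns $X$ alone. By measurable selection it suffices to prove it for one arbitrary measurable choice $v=v(X)$. Choose the level uniformly in $[1,2]$. Choose $Y$ and $K$ so that each of $Y,K,M$ is a sufficiently large fixed power of the preceding one among $L,Y,K$.

{\it A norm determined by $(\pi,\tau)$.} For $x$ in the top interval of $\alpha$, put
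$$
m_\alpha(v)=|v_\alpha|+\int_0^{h_\alpha}|\Phi_v(x,t)|\,dt,\qquad|v|_p=\Big(\frac1n\sum w_\alpha m_\alpha(v)^p\Big)^{1/p}.
$$
Integration by parts bounds $|u_v|$ by $C\sum m_\alpha(v)$, the sum being over the rectangles met. Let $e_i$ be an Auerbach basis of $(V,|\cdot|_p)$ and $\mu_\alpha=\sum_im_\alpha(e_i)$. Then $m_\alpha(v)\le|v|_p\,\mu_\alpha$ and $\sum w_\alpha\mu_\alpha^p\le Cn$. We claim that w.h.p.
\begin{equation}\label{norms}
|v|_p\le\Lambda D_p(v),\qquad\text{and}\qquad\|u_{v'}\|_1\le\Lambda L|v'|_p\ \text{ for all }v'\in V.
\end{equation}
The second bound follows from $\la_\alpha\le\Lambda w_\alpha$ and (G1).

For the first, the letters with $\la_\alpha<w_\alpha/\log n$ contribute $o(n)$ to $\sum w_\alpha\mu_\alpha^p$ w.h.p. Hence $|v|_p^p\le(\Lambda/n)\sum\la_\alpha m_\alpha(v)^p$. Put $F(x)=\int_{|t|\le\Lambda}|\Phi_v(x,t)|\,dt$. Since $v_\alpha=\Phi_v(x,t)-\Phi_v(Tx,t-h_\alpha)$, we have $m_\alpha(v)\le2F(x)+F(Tx)$, and the last sum is at most $C\int_IF^p$. Now $F$ does not depend on $x_0$, the point $x_0$ is uniform, and $|I|\le\Lambda n$. Markov's inequality gives (\ref{norms}).

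{\it Exceptional orbits.} Let $I_*$ consist of the points of $I$ within $3n/M^2$ of a multiple of $n/M$, or within $3n/M$ of the right end. At a crossing outside $I_*$, the relevant mean intervals of both adjacent letters lie in a core.

Suppose that two good levels $s<s'$ in $[1,2]$ have right ends within $3n/M$ of each other. Passing from $s$ to $s'$ prolongs at most $\Lambda n/M$ separatrices, each by at most $\Lambda$. So $s'-s\le\Lambda/M$. Now take a vertical segment of length $5L$ chosen from $X$ alone, and average over $x_0$ and the level, on the event that the level is good. The expected number of its crossings with $I$ is at most $\Lambda L$, and with $I_*$ at most $\Lambda L/M$.

Let $\Omega$ be the set of $x$ whose orbit in time $[-L,4L]$ misses $I_*$ and crosses $I$ at most $Y$ times. The weight
$$
W=\int|\psi(t)|\,|u_v|^a\,|u_v\circ h^+_{y+t}|^b\,dt
$$
depends only on $X$. So w.h.p. $\int_{X\setminus\Omega}W\le Y^{-1/2}\int_XW\le L^CY^{-1/2}D_p^p$.

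{\it Large values.} Let $\tilde u_v$ equal $u_v$ where $\max_i|u_{e_i}|\le KY^2$, and zero elsewhere. The exceptional set has measure at most $1/K$, by (\ref{norms}). By H\"older's inequality, the truncation changes the product of the means by at most $L^CK^{-1/4}D_p^p$.

On $\Omega$, a factor is changed by the truncation only if its orbit segment meets $A=\{\alpha:\mu_\alpha>K\}$. This set has at most $\Lambda n/K^p\le n/K$ letters. Let $\Omega'\subset\Omega$ be the set where $A$ is met in time $[y+L_1,3L]$. Then
$$
\int_{\Omega'}|u_v|^p\le\Lambda Y^{p+1}|v|_p^p\cdot\frac1n\sum_\alpha w_\alpha\mu_\alpha^p\,q_\alpha ,
$$
where the sum is over the letters allowed in Lemma \ref{small}, and $q_\alpha$ is the fraction of relative positions for which its conclusion fails. We have ${\mathbb E}q_\alpha\le K^{-1/6}$. By the inequalities of Markov and H\"older, truncating the second factor costs w.h.p. at most $Y^CK^{-1/30}D_p^p$. The backward flow gives the same for the first factor.

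{\it Conclusion.} Expand $\tilde u_v^a$ and $\tilde u_v^b$ into monomials in the $\tilde u_{e_i}$. These are functionals, so Lemma \ref{bounded} bounds the truncated expression w.h.p. by $K^CM^{-1/30}D_p^p$. By the choice of $Y,K,M$, all four errors are $o(L^{-3}D_p^p)$. The exceptional events which depend on $(y,\chi,\psi)$ have polynomially small probability. The Proposition is proved.

\section{Growth of cocycles.}
\subsection{The Hodge norm.}

Let $\|v\|_s$ be the Hodge norm on ${\bf g}_{\log s}X$. By \cite{F},
\begin{equation}\label{lip}
\big|\log(\|v\|_s/\|v\|_{s'})\big|\le|\log(s/s')| .
\end{equation}
Call a level {\it sound} if it is good and all rescaled widths lie in $[n^{-2},n]$. Any given level is sound w.h.p. At a sound level $s$,
\begin{equation}\label{compare}
n^{-C}\max|v_\alpha|\le\|v\|_s\le n^C\max|v_\alpha| .
\end{equation}
Indeed, each return loop has an annular neighbourhood of modulus at least $n^{-C}$, which gives the first inequality. These loops form the one-skeleton of a cell decomposition with one vertex, so $|\int v\wedge v'|\le4n^2\max|v_\alpha|\max|v'_\alpha|$. Taking $v'=*v$ gives the second.

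\begin{lemma}\label{nodrop}
For any given $s<s'$, w.h.p. $\|v\|_s\le n\|v\|_{s'}$ for all $v\in V$.
\end{lemma}

Proof. We may take $s=1$. Identify the Teichm\"uller disc with the upper half-plane so that ${\bf g}_tX$ is $ie^{-2t}$ and the horocycle flow preserving the horizontal foliation acts by real translations. The space $V$ is isotropic and constant along horocycles.

Let ${\sf G}(z)$ be the Gram matrix of a flat basis of $V$. For a Lagrangian containing $V$, the inverse Gram matrix is the imaginary part of a period matrix, and so is harmonic. The number $\xi^t{\sf G}^{-1}\xi$ is the minimum of the corresponding harmonic functions over the extensions of $\xi$ to the Lagrangian. So it is positive and superharmonic, and
$$
\int_0^1{\sf G}^{-1}(x+iy)\,dx\le C{\sf G}^{-1}(2i)\qquad(0<y\le1).
$$
Also ${\sf G}(x+i)\le C{\sf G}(2i)$ for $0\le x\le1$. Since $\Prob$ is invariant under the horocycle flow, ${\mathbb E}\,\mathrm{tr}\,({\sf G}^{-1}(iy){\sf G}(i))\le Ck$. Markov's inequality proves the Lemma.

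\subsection{Approximation.}

We have no control yet of $\Phi_v^+$ at very small scales, so we replace it by a Lipschitz cocycle. Let ${\cal T}$ be the union of the initial segments of length $1$ of the vertical separatrices of the zeros. The horizontal segments with both ends on ${\cal T}$ form $O(n)$ strips. If $f$ is constant on each strip, then the form $f\,dy$ is closed on $X\setminus{\cal T}$. Among such $f$ with periods $v$, let $f_v$ be the one whose values have the least sum of squares. It is linear in $v$, and w.h.p.
\begin{equation}\label{supf}
\sup|f_v|\le n^C\|v\|_1 .
\end{equation}
To see this, suppose that level $1/n$ is sound. Take $v_\alpha/h_\alpha$ on each rectangle $\alpha\neq\alpha_0$, and continue horizontally from $\beta_t,\beta_b$ into $\alpha_0$. This function has periods $v$ and is horizontally constant off ${\cal T}$. Average it over each strip and use (\ref{compare}).

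At a good level $s\geq n^4$, all $z_e$ are at least $sn^{-2}$, so ${\cal T}$ lies inside the sides of the rectangles, far from $I$. The horizontal foliation, read in letters and heights, does not depend on $\la$. Hence $f_v$ is adapted after $s$ is rescaled to $1$. So are its vertical averages over length $sn^{-4}$. From now on $\Phi_v$ is the integral of this $f_v$. For $v\in V_0$ we have $\int f_v\,d{\mathfrak m}=0$, since $v$ is symplectically orthogonal to the real part of the abelian differential.

\subsection{The second moment.}

Fix $L=n^\delta$ as in Proposition \ref{decor}, and set
$$
\varepsilon=\delta/5,\qquad S=L^{1/3},\qquad L_1=S^{\varepsilon/12}.
$$
For $v\in V_0$, let $\varsigma$ be the spectral measure of $f_v$ for the vertical flow, and let
$$
N(s)=N_v(s)=s^2\int(1+s|\omega|)^{-2-\varepsilon}\,d\varsigma(\omega).
$$

\begin{lemma}\label{flat}
For any given $s\geq n^4$, w.h.p. every $v\in V_0$ satisfies $\|v\|_s^2\le n^CN(s)$ and admits a real number $q$ such that, for $1\le y\le L$,
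$$
cqy-CL_1^3y^{-\varepsilon}N(s)\le N(sy)\le C\max(q,0)\,y+CL_1^3y^{-\varepsilon}N(s).
$$
\end{lemma}

Proof. Rescale so that $s=1$. Let $\chi$ be a smooth probability density on $(0,1)$. Apply Proposition \ref{decor} to the vertical average of $f_v$ against $n^4\chi(n^4t)$. For this family $D_2^2\le Cn^{4\varepsilon}N(1)\le LN(1)$. The first assertion follows from (\ref{norms}) and (\ref{compare}), again by measurable selection.

Let ${\cal C}(t)$ be the correlation function of $u_v$, so that $|{\cal C}|\le CN(1)$. Let $\phi$ be the convolution of $\chi(t)$ and $\chi(-t)$, normalized by $\phi(0)=1$, and set $\Delta(y)=y\int\phi(t/y){\cal C}(t)\,dt$. The Fourier transform of $\phi$ is nonnegative, rapidly decreasing, and bounded below on $[-2,2]$. Comparing weights on dyadic bands of frequencies gives, for dyadic $y\geq1$,
$$
c\Delta(y)\le N(y)\le C\sum_{1\le2^i\le y}2^{-\varepsilon i}\Delta(2^{-i}y)+Cy^{-\varepsilon}N(1).
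$$
Let $\phi_0$ be a smooth even cutoff equal to $1$ on $[-2,2]$, and put $q=\int\phi_0(t/L_1){\cal C}(t)\,dt$. We have $|\phi(t/y)-1|\le Ct^2/y^2$, and Proposition \ref{decor} applies to $\phi(t/y)(1-\phi_0(t/L_1))$. Hence $\Delta(y)=qy+O(L_1^3N(1)/y)$ for dyadic $y\le L$. Since $N$ changes by a bounded factor when its argument is doubled, the Lemma is proved.

\medskip

Below, exponents of $n$ denoted by $C,C_0,C_1$ do not depend on the parameter $A$. Multiplicative constants may depend on it.

\begin{proposition}\label{growth}
There is $C_0$ such that, for every fixed integer $A>C_0$, w.h.p. every nonzero $v\in V_0$ admits a number $Q=n^{O(1)}\|v\|_1^2$ with
$$
cQs\le N(s)\le C\sup_{y\le s}\|\Phi_v(\cdot,y)\|_2^2\le CQs\qquad(n^{C_0}\le s\le n^A).
$$
Moreover, $\|v\|^2_{n^A}=n^{A+O(1)}\|v\|_1^2$.
\end{proposition}

Proof. Apply Lemma \ref{flat} at the boundedly many levels $s_j=n^4S^j\le n^A$. Suppose that
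\begin{equation}\label{alt}
N(s_{j+1})\geq S^{-\varepsilon/2}N(s_j).
\end{equation}
For $y\geq S$ the error term is at most $CS^{-3\varepsilon/4}N(s_j)=o(N(s_{j+1}))$. So $q>0$, and $N(s_jy)$ is comparable to $qy$ for $S\le y\le S^2$. In particular (\ref{alt}) holds for $j+1$. By induction, $N(s)/s$ is constant up to a bounded factor on $[s_{j+1},n^A]$.

If (\ref{alt}) fails for all indices below $j$, then $N(s_j)\le S^{-\varepsilon j/2}n^C\|v\|_1^2$, by (\ref{supf}). On the other hand, $N(s_j)\geq n^{-C}\|v\|_1^2$ by Lemmas \ref{flat} and \ref{nodrop}. So (\ref{alt}) holds for some $j$ bounded independently of $A$. Set $s_*=s_{j+1}$ and $Q=N(s_*)/s_*$.

The formula $\|\Phi_v(\cdot,y)\|_2^2=\int|e^{i\omega y}-1|^2\omega^{-2}d\varsigma$ gives
$$
cN(s)\le\sup_{y\le s}\|\Phi_v(\cdot,y)\|_2^2\le C\sum_{i\geq0,\ 2^{-i}s\geq s_*}N(2^{-i}s)+Cs_*^2\sup|f_v|^2 .
$$
This proves the first assertion for large $C_0$.

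The upper bound for $\|v\|_{n^A}$ is in Lemma \ref{flat}. For the lower bound we decompose arcs as in \cite{Z,B1}. W.h.p. the levels $n^4,n^5,\dots,n^A$ are sound. A vertical arc of length at most $n^A$ is then a union of at most $n^C$ full crossings of rectangles of each of these levels, and of two arcs of length at most $n^5$. By (\ref{compare}), (\ref{supf}) and Lemma \ref{nodrop}, $|\Phi_v|\le n^C\|v\|_{n^A}$ on such arcs. Hence $Qn^A\le n^C\|v\|_{n^A}^2$, and the Proposition is proved.

\medskip

Proof of Corollary \ref{exponents}. For $v\in E_k$, the variable $\log(\|v\|_{n^A}/\|v\|_1)/\log n^A$ has mean $\theta_k$ on $\HH$. It is bounded by $1$, by (\ref{lip}), and equals $1/2+O(1/A)$ w.h.p. Let $n\to\infty$ and then $A\to\infty$.

\subsection{Small scales.}

\begin{lemma}\label{approx}
W.h.p., $|\Phi_v^+(x,y)-\Phi_v(x,y)|\le n^C\|v\|_1$ for all $v\in V_0$ and all vertical arcs.
\end{lemma}

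Proof. The two cocycles agree on full crossings of rectangles of level $n^4$. By (\ref{supf}), it suffices to bound $\Phi_v^+$ on arcs of length at most $n^5$.

By Proposition \ref{growth}, there is a fixed power $B$ of $n$ such that, for any given $s$, w.h.p. $\|v\|_{s/B}\le B^{-1/3}\|v\|_s$ on $V_0$. Call $j\geq0$ {\it bad} if this fails for $s=n^5B^{-j}$, or if this level is not sound. The sequence of these events is stationary. By the maximal ergodic inequality, w.h.p. for every $j$ at most $j/100$ of the indices $0,\dots,j$ are bad. By (\ref{lip}), the norm at index $j$ is then at most $n^5B^{-0.3j}\|v\|_1$.

Decompose the arc along the levels which are not bad. It contains at most $n^CB^{1+j/100}$ pieces of index $j$. By (\ref{compare}) and the continuity of $\Phi_v^+$, its value is at most $\sum_jn^CB^{j/100-0.3j}\|v\|_1$. The Lemma is proved.

\section{Proof of the limit theorems.}
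\subsection{Tightness.}

\begin{lemma}\label{fourth}
There is $C_1$ such that, for every fixed $A>C_1$, w.h.p. every $v\in V_0$ satisfies $\|\Phi_v(\cdot,s)\|_4\le C\sqrt{Qs}$ for $n^{C_1}\le s\le n^A$.
\end{lemma}

Proof. Put ${\mathfrak r}(s)=\sup_{y\le s}\|\Phi_v(\cdot,y)\|_4/\sqrt{Qs}$. Fix $s\geq n^{C_0}$ and rescale it to $1$. For dyadic $y\le2S^2$, let $u_y=\int_0^1\Phi_v(h_t^+\,\cdot\,,y)\,dt$. If $L_1\le t\le2L_1$, then
$$
\|u_{2y}-u_y-u_y\circ h^+_{y+1+t}\|_4\le CL_1D_4 .
$$
Average over $t$ against a nonnegative test function. Since $u_y$ has zero mean, Proposition \ref{decor} bounds the average of $\|u_y+u_y\circ h^+_{y+1+t}\|_4^4$ by $2\|u_y\|_4^4+6\|u_y\|_2^4+D_4^4$. Thus
$$
\|u_{2y}\|_4\le2^{1/4}\|u_y\|_4+2\|u_y\|_2+CL_1D_4 .
$$
Iterate this, bounding $\|u_y\|_2$ by Proposition \ref{growth}, and pass to arbitrary lengths by binary expansion. In the original units,
$$
{\mathfrak r}(sy)\le C+CL_1y^{-1/4}{\mathfrak r}(s)\le C+S^{-1/5}{\mathfrak r}(s)\qquad(S\le y\le S^2).
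$$
By (\ref{supf}), ${\mathfrak r}(n^{C_0})\le n^C$. Apply the last inequality at the levels $n^{C_0}S^j$. After a number of steps independent of $A$, the function ${\mathfrak r}$ is bounded and remains so. The Lemma is proved.

\medskip

Fix a large integer $A$ and put $s=n^A$. Choose a basis of $V_0$ orthonormal for the quadratic form $v\mapsto N_v(s)$. Let $W(\tau)$, $0\le\tau\le1$, be the process on $(X,{\mathfrak m})$ whose coordinates are the $\Phi_v(x,\tau s)$, with $v$ in this basis. For these vectors $Qs$ is bounded above and below, and $\|v\|_1\le n^{C-A/2}$.

By Lemma \ref{fourth}, $\|W(\tau)-W(\tau')\|_4\le C|\tau-\tau'|^{1/2}$ when $|\tau-\tau'|\geq n^{C_1-A}$. By (\ref{supf}), the oscillation of $W$ on shorter intervals tends to zero uniformly. By Kolmogorov's criterion, the laws of $W$ are tight along any sequence of surfaces satisfying these bounds. By Lemma \ref{approx}, replacing $\Phi_v$ by $\Phi_v^+$ changes $W$ by $o(1)$.

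\subsection{Independence of increments.}

\begin{lemma}\label{indep}
Fix $0<\tau_1<\dots<\tau_q\le1$ and $\xi_1,\dots,\xi_q\in{\mathbb R}^{k-1}$. The covariance on $(X,{\mathfrak m})$ of
$$
\exp\Big(i\sum_{l<q}\xi_l\cdot W(\tau_l)\Big)\qquad\text{and}\qquad\exp\big(i\xi_q\cdot(W(\tau_q)-W(\tau_{q-1}))\big)
$$
tends to zero in $\Prob$-probability.
\end{lemma}

Proof. Choose a new $L$, a power of $n$ so small that $L^{3kq}\le M^{1/20}$ and that Section 3 applies. Set $L_1=\sqrt L$, and rescale so that $s=L/2$. Let $v_l\in V_0$ correspond to $\xi_l$. By Proposition \ref{growth}, $D_2(v_l)\le CL^{-1/2}$. So $|v_l|_2\le1$ w.h.p., by (\ref{norms}).

Replace each increment by its average over unit vertical shifts. Move the last increment forward by $1+t$, where $L_1\le t\le2L_1$. By Proposition \ref{growth}, these changes are $o(1)$ in $L^2$. For fixed vectors $v_l\in V$, the two exponentials are now functionals bounded by $1$. By Lemma \ref{bounded}, the average of their covariance against a nonnegative test function of integral comparable to $L_1$ is $O(1/L_1)$, with probability at least $1-M^{-1/10}$.

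Our vectors depend on $\la$, so take an $L^{-2}$-net in the unit ball of $(V,|\cdot|_2)$. It depends only on $(\pi,\tau)$ and gives at most $L^{3kq}$ tuples. The estimate holds w.h.p. for all of them. By the second inequality of (\ref{norms}), passing to the nearest tuple changes the covariance by at most $\Lambda/L$. The Lemma is proved.

\medskip

Proof of Theorem \ref{main}. By a diagonal argument, there are events of probability tending to $1$ on which the bounds of Section 5.1 hold and the covariances in Lemma \ref{indep} tend to zero for all rational data. Take any sequence of surfaces in these events, and any limit of the laws of $W$.

The limit is a continuous process with stationary, independent and centred increments. It is therefore a Brownian motion with some covariance matrix. Second moments converge, because fourth moments are bounded. The lower bound in Proposition \ref{growth} holds for every $v\in V_0$, so the covariance matrix is nondegenerate. After normalizing the covariance at $\tau=1$, the limit is ${\cal W}$.

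Thus $d(\eta_X,{\cal W})\to0$ in probability along our arbitrary sequence of strata, and hence along any sequence of non-hyperelliptic components. Theorem \ref{main} is proved.

\subsection{Ergodic integrals.}

Proof of Theorem \ref{integrals}. For nonzero $v\in E_i$, the two ratios
$$
\sup_{x,\ \tau\le1}|\Phi_v^+(x,\tau e^s)|\big/\|v\|_{e^s},\qquad\|\Phi^+_v(\cdot,e^s)\|_2\big/\|v\|_{e^s}
$$
are positive finite functions of ${\bf g}_sX$. By the ergodic theorem they are $e^{o(s)}$ outside a set of $s$ of density zero. Also $\|v\|_{e^s}=e^{\theta_is+o(s)}$.

Let $i\le k$ be the first index for which $v(f)$ has a nonzero component. By the approximation theorem recalled in Section 1.1, outside a set of density zero the normalized process ${\mathfrak S}_s[f,x]$ differs uniformly by $o(1)$ from the normalized cocycle of this component. The law of the latter is the image of $\eta_{{\bf g}_sX}$ under the scalar product with a unit vector. Its distance to the Wiener measure is therefore at most $d(\eta_{{\bf g}_sX},{\cal W})$. Theorem \ref{main} and the ergodicity of ${\bf g}_s$ on $\HH$ now prove Theorem \ref{integrals}, with $2\epsilon_g$ in place of $\epsilon_g$.

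\end{document}
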